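# Every link is a sublink of a hyperbolic link with a spherical CR uniformization and faithful unipotent cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct cusped hyperbolic 3-manifolds with spherical CR uniformizations whose holonomy is faithful and unipotent on every cusp. Every link in every closed orientable 3-manifold is a sublink of a link whose complement is one of these manifolds. A variant has holonomy in the Gauss–Picard group.

## 1. Introduction

A *spherical CR structure* is a $(\mathrm{PU}(2,1),S^3)$-structure. A *uniformization* of $M$ is a homeomorphism $M\cong\Omega/\Gamma$, where $\Gamma<\mathrm{PU}(2,1)$ is discrete and acts freely on its domain of discontinuity $\Omega\subset S^3$.

### Previous results

Falbel [F] found a representation of the figure eight knot group in $\mathrm{PU}(2,1,\mathbb Z[\omega])$ that is faithful and unipotent on the boundary torus. As the published version of [F] states, the associated structure is branched. The limit set is all of $S^3$, so this representation gives no uniformization. Deraux [D] records as open whether it is the holonomy of any unbranched structure.

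Schwartz [S] uniformized the Whitehead link complement and infinitely many closed hyperbolic manifolds. Deraux and Falbel [DF] uniformized the figure eight knot complement. Further examples include:

- a second uniformization of the Whitehead link complement [PW], and infinitely many of its Dehn fillings [A1];
- the manifold s782 [JWX], and infinitely many of its fillings [MX2];
- the magic manifold and several other link complements [MX1, MXX, Q].

These examples come from triangle groups and their relatives. Acosta [A2, §2.4] notes that in all uniformizations of cusped hyperbolic manifolds then known, the peripheral holonomy is cyclic. To my knowledge, no uniformization of a cusped hyperbolic manifold has been shown to have the faithful boundary holonomy of Falbel's theorem. I also know of no uniformization result that applies to arbitrary links or arbitrary ambient manifolds.

### New results

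**Theorem A.** For every sufficiently large odd $n$ there is a torsion-free discrete group $\Gamma_n<\mathrm{PU}(2,1)$, with connected domain of discontinuity $\Omega_n$, such that the manifolds $M_n=\Omega_n/\Gamma_n$ have the following properties.

1. $M_n$ admits a complete hyperbolic metric of finite volume, with $2n^2+2$ cusps.
2. The holonomy maps the fundamental group of every cusp isomorphically onto a unipotent group $\mathbb Z^2$.
3. Let $L_0$ be a link, possibly empty, in a closed connected orientable 3-manifold $N$. For every sufficiently large odd $n$, there is a link $L\subset N$ having $L_0$ as a sublink such that $N\setminus L\cong M_n$.

In particular, infinitely many hyperbolic link complements in $S^3$ have uniformizations with faithful unipotent boundary holonomy. Additional components are needed in general. The figure eight knot complement has only one uniformization with unipotent boundary holonomy, and its peripheral holonomy is cyclic [DF].

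**Theorem B.** For every even $n\ge2$, a torsion-free subgroup of $\mathrm{PU}(2,1,\mathbb Z[i])$ with connected domain of discontinuity uniformizes a finite-volume hyperbolic manifold $M_n^0$ with $2n^2+2n+2$ cusps. The holonomy is unipotent on all cusps and faithful on $2n^2+2$ of them. Property 3 holds for the manifolds $M_n^0$, with "even" in place of "odd".

The last result answers the question recorded in [D]. It is a direct application of the Gromov–Phillips theorem, and it explains why uniformization is the substantial problem.

**Proposition C.** Every representation $\pi_1(S^3\setminus K)\to\mathrm{PU}(2,1)$, where $K$ is a knot, is the holonomy of an unbranched spherical CR structure on $S^3\setminus K$. This applies to Falbel's representation.

We give no explicit lower bound for $n$ in Theorem A, and we do not claim that $\Gamma_n$ lies in a Picard group. Proposition C gives no control of the structure at the end.

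### Method and credit

We glue copies of the exterior of a square grid of tangent spheres. This gives a complex hyperbolic manifold with ends of ranks one and two. One real deformation parameter then closes all the rank one ends and keeps the rank two ends.

Chains of tangent spheres appear in [DG]. Closing a cusp by making a parabolic element elliptic is the idea of Schwartz's horotube surgery [S]; we prove the version we need, which allows rank two ends. The real hyperbolic structure is obtained as for fully augmented links (Agol and D. Thurston, appendix to [L]). Property 3 is in the spirit of the universal links of [CT].

A *Dehn filling* may fill any subset of the torus ends. A filling of a filling is thus a filling.

## 2. A uniformization criterion

Put $G=\mathrm{PU}(2,1)$, acting on the closed ball
$$B=\{[w:z:s]\in\mathbb{CP}^2:\ \operatorname{Re}(w\bar s)\ge |z|^2\}.$$
Its interior $\mathbf H$ is the complex hyperbolic plane. Let $\infty=[1:0:0]$. On $B^*=B\setminus\{\infty\}$ we set $s=1$ and use the coordinates
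$$x+iy=z,\qquad v=\operatorname{Im}(w-z^2),\qquad u=\operatorname{Re}w-|z|^2\ge0 .$$
For $\lambda\in\mathbb R$, define elements of $G$ by the linear maps
$$I(w,z,s)=(s,-z,w),$$
$$A_\lambda(w,z,s)=(w+2\lambda z+\lambda^2s,\ z+\lambda s,\ s),\qquad T_\lambda(w,z,s)=(w+i\lambda s,\ z,\ s).$$
The map $A_\lambda$ adds $\lambda$ to $x$, and $T_\lambda$ adds $\lambda$ to $v$. Each fixes the other three coordinates. For $\lambda\neq0$ they generate a unipotent $\mathbb Z^2$.

A *$B$-manifold* is a 4-manifold with boundary that has charts onto open subsets of $B$, with transition maps in $G$. A *standard end* is a quotient $U/Q$ such that:

- $Q<G$ is infinite and discrete, fixes $\infty$, and acts freely and properly on $B^*$;
- $U\subset B^*$ is a closed, connected, $Q$-invariant region whose frontier is compact modulo $Q$.

**Lemma 1.** Let $X$ be a connected $B$-manifold obtained from a compact part $K$ by attaching finitely many standard ends along their frontiers. Then its holonomy is injective, with discrete torsion-free image $\Gamma$, and $X\cong(\mathbf H\cup\Omega)/\Gamma$, where $\Omega$ is the domain of discontinuity of $\Gamma$.

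*Proof.* We first show that $\operatorname{int}X$ is complete. Let $\sigma:[0,1)\to\operatorname{int}X$ have finite length. If $\sigma$ eventually stays in an end, its tail lifts to the closed subset $U\cap\mathbf H$ of $\mathbf H$, so it converges.

Otherwise $\sigma$ accumulates at some $q\in K$. Suppose $q\in\partial X$, and take a chart neighbourhood $V$ of $q$. The distance to the complement of $V$ tends to infinity as one approaches $q$. So the tail of $\sigma$ stays in $V$, and gives a path of finite length in $\mathbf H$ accumulating on $\partial B$. This is impossible. Hence $q$ is interior and $\sigma$ converges to $q$.

The developing map therefore identifies $\operatorname{int}\widetilde X$ with $\mathbf H$, and $\Gamma\cong\pi_1X$ is discrete and torsion-free. A local homeomorphism that is injective on a dense open subset of a manifold is injective. So $\widetilde X=\mathbf H\cup\Omega'$ with $\Omega'$ open in $\partial B$. Properness of the action gives $\Omega'\subset\Omega$.

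Suppose $p\in\Omega\setminus\Omega'$. The preimage of $K$ is the orbit of a compact set, so it is closed in $\mathbf H\cup\Omega$. Choose a neighbourhood $V$ of $p$ that misses it, with $V\cap\mathbf H$ connected. Then $V\cap\mathbf H$ lies in one lift of one end. This lift has the form $\gamma U\subset\widetilde X$, with $\gamma\in G$ and $\gamma Q\gamma^{-1}<\Gamma$. Hence $p\in\gamma U\cup\{\gamma\infty\}$. But $p\notin\widetilde X$, and $\gamma\infty$ is a limit point. This is a contradiction. ∎

## 3. A grid of tangent spheres

Put $A=A_2$, $T=T_2$ and $P=\langle A,T\rangle$. In $B^*$ let
$$O=\{|w|\le1\},\qquad S=\{|w|=1\}.$$
The hypersurface $S$ is transverse to $\partial B$. The involution $I$ preserves $S$ and exchanges its two sides.

On $O$ we have $|z|^2+u=\operatorname{Re}w\le1$, and $|z|=1$ forces $w=1$. Suppose $O$ meets $A^jT^lO$ with $(j,l)\ne(0,0)$.

- If $j\ne0$, a common point has $z=j=\pm1$ and $w=1$. Comparing $v$-coordinates gives $l=0$.
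- If $j=0$, then $|w|\le1$ and $|w-2il|\le1$. So $l=\pm1$, $w=il$ and $z=0$.

Thus distinct translates of $O$ meet only at the $P$-orbits of the points
$$p_A:\ (z,w)=(1,1),\qquad p_T:\ (z,w)=(0,i).$$
Let $Z$ be the union of these two orbits, and set
$$D=B^*\setminus\Big(Z\cup\bigcup_{\gamma\in P}\gamma\{|w|<1\}\Big).$$
The *faces* $\gamma(S\setminus Z)$ of $D$ are pairwise disjoint, and $I$ preserves $S\setminus Z$.

For $n\geq 2$ put $P_n=\langle A^n,T^n\rangle$. The *central piece* $D/P_n$ has $n^2$ faces, indexed by $\gamma\in P/P_n$. For each of them take a *leaf*, which is a copy of $D/P$ and has a single face. For $q\in S\setminus Z$, glue the point $\gamma q$ of the central piece to the point $Iq$ of leaf $\gamma$. The result is a $B$-manifold $X_n^0$. Put $M_n^0=\partial X_n^0$.

Each of the $n^2+1$ pieces has a standard end $\{y^2+u\ge4\}$, which we call a *rank two end*. It meets $M_n^0$ in two torus ends, $y\ge2$ and $y\le-2$. The other ends come from $Z$.

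Let $E$ stand for either $A$ or $T$. Write $p=p_E$ and $g_\lambda=E_\lambda I$, and define
$$h_\lambda=\frac{|ws-z^2|}{|w-\lambda z+s|^2}\quad(E=A),\qquad 
h_\lambda=\frac{\operatorname{Re}(w\bar s)}{|w|^2-\lambda\operatorname{Im}(w\bar s)+|s|^2}\quad(E=T).$$
Substitution shows that $g_\lambda$ preserves each numerator and each denominator. The denominators do not vanish on $B$ if $0<\lambda<2$, and vanish only at $p$ if $\lambda=2$. Write $g=g_2$ and $h=h_2$.

The change of coordinates $I\circ E_{-1}$ sends $p$ to $\infty$. In the new coordinates,
$$\begin{array}{lll}
E=A:& g=A_{-1},& h=|u+2y^2+iv|,\\
E=T:& g(z,w)=(iz,\,w-i),\quad& h=|z|^2+u .
\end{array}\tag{1}$$
For $c>0$ we read off three facts.

- The set $\{h\le c\}$ is compact modulo $\langle g\rangle$.
- The number $c$ is a regular value of $h$ and of $h|_{\partial B}$.
- The level set $\{h=c\}$ is a closed disc times $\mathbb R$.

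**Lemma 2.** There is $c>0$, independent of $n$, such that $X_n^0$ consists of a compact part, the rank two ends, and $2n$ disjoint standard ends $\{h\ge c\}/\langle g^{2n}\rangle$. There are $n$ of these *rank one ends* for each choice of $E$.

*Proof.* Let $R=\{|s|\le|w|\}\subset B\setminus\{p\}$ be the closed exterior of $O$. Then $gR=EO\setminus\{p\}\subset\operatorname{int}R$, so the sets $g^jR$ are nested. Since $s\circ g=w$,
$$g^{-j}R=\{|s\circ g^{j}|\le|s\circ g^{j+1}|\}.$$
For $E=A$ and $E=T$ respectively,
$$s\circ g^j=s+2j(z-s)+j^2(w-2z+s),\qquad s\circ g^j=i^j\big(s-j(s+iw)\big).$$
The leading coefficients vanish on $B$ only at $p$. So a compact subset of $B\setminus\{p\}$ lies in $g^{-j}R$ and misses $g^jR$ for all large $j$.

It follows that the translates of $F=R\setminus\operatorname{int}gR$ tile $B\setminus\{p\}$ locally finitely, and only consecutive tiles meet. In particular $F\cap\{h\le c\}$ is compact. The *wedges* $F\cap\{h\ge c\}$ are therefore punctured neighbourhoods of $p$ in $F$, and they shrink to $p$ as $c\to\infty$.

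Near $p$ the sets $F$ and $D$ coincide. So for large $c$, the tangency points of the pieces have disjoint neighbourhoods that are copies of a wedge. The side $S$ of one wedge is glued to the side $ES$ of the next by $q\mapsto EIq=gq$. This chain alternates between the central piece and the leaves, follows one row or column of the grid, and closes after $2n$ wedges. ∎

By Lemma 1, $M_n^0$ is uniformized by a torsion-free subgroup of $\langle A,T,I\rangle$. The universal cover of $X_n^0$ is tiled by translates of $D$. The set $D\cap\partial B$ is connected and meets every face, as the next section makes explicit. Hence the domain of discontinuity is connected. Equivalently,
$$\pi_1M_n^0\to\pi_1X_n^0\quad\text{is onto.}\tag{2}$$

## 4. The manifold $M_n^0$

Choose a continuous function $\psi(x,y)$ that is 2-periodic in $x$ and equals $xy$ on the unit disc. This is possible because the translated discs touch only where $y=0$. Put $t=v+2\psi(x,y)$.

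In the coordinates $(x,y,t)$ on $\partial B\setminus\{\infty\}$, the group $P$ acts by the translations $2\mathbb Z\times0\times2\mathbb Z$. On $O\cap\partial B$ we have $t=\operatorname{Im}w$, and
$$O\cap\partial B=\{(x^2+y^2)^2+t^2\le1\}.$$
The four tangency points on this ball are $(\pm1,0,0)$ and $(0,0,\pm1)$.

On its boundary sphere, $I(z,t)=(-ze^{-i\arg w},-t)$ with $|\arg w|\le\pi/2$. Scaling $\arg w$ to zero gives an isotopy from $I$ to the antipodal map that is stationary on the four tangency points. For topological purposes we may therefore glue the pieces of $M_n^0$ by the antipodal map.

**Lemma 3.** $M_n^0$ has a complete hyperbolic metric of finite volume. There is $\delta>0$, independent of $n$, such that the rank one ends have disjoint horoball neighbourhoods, each of whose boundary tori is cut by the faces into $2n$ flat annuli of width $\delta$.

*Proof.* The half $y\ge0$ of $D\cap\partial B$ is the region on and above the graph of a continuous function of $(x,t)$, with $Z$ removed. The $(x,t)$-plane is a checkerboard of curvilinear squares with vertex set $Z$. The black squares are the translates of $\{x^4+t^2\le1\}$.

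Straighten this to the checkerboard whose black squares are the translates of $\{|x|+|t|\le1\}$. Do so equivariantly under $P$ and $(x,t)\mapsto(-x,-t)$. Shifting along lines in the $y$-direction then identifies the half $y\geq0$ with an ideal polyhedron in the upper half-space model of $\mathbf H^3_{\mathbb R}$. It is the region above the unit hemispheres circumscribed about all the squares. Adjacent centres are $\sqrt2$ apart, so all dihedral angles are $\pi/2$.

Double this polyhedron along its white faces. This makes $D\cap\partial B$ a hyperbolic manifold with totally geodesic boundary. The group $P$ and the antipodal map act by isometries, and the volume modulo $P$ is finite.

Choose small horoballs of equal Euclidean size at the points of $Z$. All gluings match these horoballs, so the glued metric is complete. Each wedge contributes the same flat annulus to a cusp torus. ∎

We also need a description as a link complement. Shrink the tangent balls to small disjoint balls, and stretch each deleted tangency point into a deleted segment joining two of them. Each piece of $M_n^0$ becomes $\mathbb T^2\times\mathbb R$ with the following removed: a square grid in $\mathbb T^2\times0$, and small open balls about its vertices. The grid is $n\times n$ in the central piece and $1\times1$ in a leaf. Therefore
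$$M_n^0=Y\setminus W,\tag{3}$$
where $Y$ is a connected sum of $n^2+1$ copies of $\mathbb T^2\times\mathbb R$.

The link $W$ has $n$ *horizontal* components, in the $x$-direction, and $n$ *vertical* components, in the $t$-direction. They correspond to the rank one ends. A meridian of a component is a small loop about a puncture of a face. It therefore lifts to a closed loop in $\{h\geq c\}$.

## 5. Closing the rank one ends

Fix $c$ as in Lemma 2. In this section $n$ is odd, and
$$k=2n,\qquad \varphi=\pi/k,\qquad \zeta=e^{i\varphi},\qquad\lambda=2\cos\varphi .$$
For each $E$, define the *cap* $C=\{h_\lambda\ge2c\}\subset B$ and its frontier $\Sigma=\{h_\lambda=2c\}$.

**Lemma 4.** For large odd $n$ we have $g_\lambda^k=1$, and there is a continuous function $m:B\to\mathbb C$ with these properties.

(a) $m\circ g_\lambda=\zeta^{\pm2}m$, and $m\to1$ uniformly on compact subsets of $B\setminus\{p\}$ as $n\to\infty$.

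(b) $\Sigma$ is a solid torus on which $m\neq0$, and $\arg m:\Sigma\to S^1$ is a homotopy equivalence.

(c) $C\cap\partial B$ is a solid torus, and $\arg m$ has degree $\pm1$ on its meridian.

*Proof.* **Case $E=A$.** Use the affine coordinates
$$\eta_\pm=\frac{w-2\zeta^{\pm1}z+\zeta^{\pm2}s}{w-\lambda z+s},$$
and put $m=\eta_+$. Substitution gives $\eta_\pm\circ g_\lambda=\zeta^{\mp2}\eta_\pm$. This proves $g_\lambda^k=1$ and the first part of (a). The second part follows from $\zeta\to1$.

Expanding gives
$$2-|\eta_+|^2-|\eta_-|^2=\frac{8\sin^2\!\varphi\,(\operatorname{Re}(w\bar s)-|z|^2)}{|w-\lambda z+s|^2},\qquad 
1-\eta_+\eta_-=\frac{4\sin^2\!\varphi\,(ws-z^2)}{(w-\lambda z+s)^2}.$$
Put $\sigma=\eta_+\eta_-$, $r=|\eta_+|^2-|\eta_-|^2$ and $\varepsilon=8c\sin^2\varphi$. Take $n$ so large that $\varepsilon<1$. Then $(\arg m,\sigma,r)$ identifies $\{h_\lambda\le2c\}$ with
$$S^1\times\{(\sigma,r):\ |1-\sigma|\le\varepsilon,\ \ r^2+4|\sigma|^2\le4\}.$$
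The cylinder $|1-\sigma|=\varepsilon$ meets the solid ellipsoid in a disc. This gives (b).

The solid cylinder meets the boundary of the ellipsoid in a disc. So $\{h_\lambda\le2c\}\cap\partial B$ is a solid torus. Its core is the great circle $\eta_-=\bar\eta_+$, which is unknotted. The complementary region $C\cap\partial B$ is thus a solid torus whose meridian is a longitude of the first. This gives (c).

**Case $E=T$.** Use the affine coordinates
$$m=\frac{w-i\zeta^{-1}s}{w-i\zeta s},\qquad \eta=\frac{2\sqrt{\sin\varphi}\;z}{w-i\zeta s}.$$
Then
$$B=\{|m|^2+|\eta|^2\le1\},\qquad g_\lambda(m,\eta)=(\zeta^2m,\ i\zeta\eta),\qquad h_\lambda=\frac{1-|m|^2}{2\sin\varphi\,(1+|m|^2)} .$$
Since $n$ is odd, $(i\zeta)^k=(-1)^{n+1}=1$, so $g_\lambda^k=1$. When $4c\sin\varphi<1$, the cap is $\{|m|\le r_0\}\cap B$ for some $0<r_0<1$. Properties (a), (b) and (c) follow. ∎

**Proposition 5.** For large odd $n$ there is a manifold $M_n$ that is uniformized by a torsion-free group with connected domain of discontinuity and satisfies properties 1 and 2 of Theorem A. It is obtained from $Y$ by an integral surgery on every component of $W$.

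*Proof.* **Step 1: deforming the structure.** The sets $\gamma(O\setminus Z)$, for $\gamma\in P$, form a locally finite family of disjoint closed subsets of $B^*\setminus Z$. They lie in $\{y^2+u\le1\}$. Using a $P$-invariant cutoff function, choose smooth real functions $\alpha,\beta$ on $B^*\setminus Z$ such that:

- $\alpha\circ A=\alpha+1$, $\ \alpha\circ T=\alpha$, $\ \beta\circ A=\beta$ and $\beta\circ T=\beta+1$;
- $\alpha=\beta=0$ near $O\setminus Z$;
- $\alpha=x/2$ and $\beta=v/2$ where $y^2+u\ge2$.

Define
$$\Phi_\lambda(x,y,v,u)=\big(x+(\lambda-2)\alpha,\ y,\ v+(\lambda-2)\beta,\ u\big).$$
This map preserves the boundary and is the identity near $S\setminus Z$. It satisfies $\Phi_\lambda A=A_\lambda\Phi_\lambda$ and $\Phi_\lambda T=T_\lambda\Phi_\lambda$.

Remove from $D$ the part $h>3c$ of every wedge. What remains is compact modulo $P$, apart from the region $y^2+u\geq2$, where $\Phi_\lambda$ is linear and invertible. So $\Phi_\lambda$ is a local diffeomorphism on what remains once $\lambda$ is close to 2. The required closeness does not depend on the number of pieces.

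Use $\Phi_\lambda$ to define new charts on each piece. The transition maps are products of $A_\lambda^{\pm1}$, $T_\lambda^{\pm1}$ and $I$. We obtain a new $B$-structure on $X_n^0$ with its rank one ends truncated. The rank two ends remain standard, with groups $\langle A_\lambda,T_\lambda\rangle$ and $\langle A_\lambda^n,T_\lambda^n\rangle$.

On the shell $\{c\le h\le3c\}\subset B\setminus\{p\}$, the new structure develops by
$$f_\lambda(g^jq)=g_\lambda^j\Phi_\lambda(q)\qquad(q\in F).$$
This is well defined and smooth, because near $S$ we have $\Phi_\lambda(q)=q$ and $\Phi_\lambda(gq)=E_\lambda Iq=g_\lambda q$. Moreover $f_\lambda g=g_\lambda f_\lambda$, and $f_\lambda\to\mathrm{id}$ in $C^1$ on compact sets as $\lambda\to2$.

**Step 2: attaching the caps.** The function $h_\lambda\circ f_\lambda$ is $g$-invariant. It converges to $h$ in $C^1$ on the compact quotient of the shell by $\langle g\rangle$. Neither $h$ nor $h|_{\partial B}$ has critical points there. So for large $n$ the hypersurface
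$$\Sigma'=\{h_\lambda\circ f_\lambda=2c\}$$
is obtained from $\{h=2c\}$ by a small $g$-equivariant isotopy.

Since $g_\lambda^k=1$, the map $f_\lambda$ induces
$$\bar f:\Sigma'/\langle g^k\rangle\to\Sigma .$$
This is a local homeomorphism between compact solid tori, hence a covering. We claim that it has degree one.

Fix a path in $\{h=2c\}$ from a point to its $g$-image. Move it by the isotopy to a path $\tau$ in $\Sigma'$. The paths $f_\lambda\tau$ stay in a fixed compact subset of $B\setminus\{p\}$, on which $|m-1|<1/2$ for large $n$. So the change of $\arg m$ along $f_\lambda\tau$ has absolute value less than $\pi$. By Lemma 4(a) it is congruent to $\pm2\pi/k$ modulo $2\pi$. It therefore equals $\pm2\pi/k$.

The paths $\tau,g\tau,\dots,g^{k-1}\tau$ form a loop in $\Sigma'/\langle g^k\rangle$ on which $\arg m\circ\bar f$ has degree $\pm1$. By Lemma 4(b), $\bar f$ is onto on fundamental groups. This proves the claim.

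Cut off each rank one end along $\Sigma'/\langle g^k\rangle$, and attach a copy of $C$ by $\bar f$. The retained side develops locally into $\{h_\lambda\le2c\}$, so the result is a $B$-manifold $X_n$. It consists of a compact part and $n^2+1$ standard ends. By Lemma 1,
$$X_n=(\mathbf H\cup\Omega_n)/\Gamma_n$$
with $\Gamma_n$ discrete and torsion-free. Put $M_n=\partial X_n=\Omega_n/\Gamma_n$.

The caps have trivial holonomy and connected frontiers. By van Kampen's theorem and (2), $\pi_1M_n\to\Gamma_n$ is onto. Since $M_n$ is connected, so is $\Omega_n$.

The ends of $M_n$ are the $2n^2+2$ quotients of the half-spaces $\pm y\ge2$ by $\langle A_\lambda,T_\lambda\rangle$ or $\langle A_\lambda^n,T_\lambda^n\rangle$. This proves property 2.

**Step 3: the slopes.** By Lemma 4(c), $M_n$ is a Dehn filling of $M_n^0$ at the components of $W$. On each filled torus, the degree of $\arg m\circ\bar f$ is a homomorphism $\mathbb Z^2\to\mathbb Z$. It takes the value $\pm1$ on the filling slope. It vanishes on the meridian of $W$, which lifts to a loop in the contractible space $\Sigma'$. So the slope and the meridian form a basis of $\mathbb Z^2$, and the surgery is integral.

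The slope also generates $\pi_1(\Sigma'/\langle g^k\rangle)=\langle g^k\rangle$. It therefore crosses all $k$ annuli of Lemma 3 and has length at least $k\delta$.

Filling cusps of a finite-volume hyperbolic 3-manifold along slopes of length greater than $2\pi$, measured on disjoint horoball neighbourhoods, gives a finite-volume hyperbolic manifold. This is the Gromov–Thurston theorem combined with geometrization; see [FKP, Theorem 1.1]. Property 1 follows once $k\delta>2\pi$. ∎

## 6. Every link complement is a Dehn filling

On the standard Heegaard torus of $S^3$, draw $n$ parallel longitudes, called horizontal, and $n$ parallel meridians, called vertical. Resolve each of the $n^2$ intersections into a crossing in either way. We call the result a *woven link of order $n$*.

**Lemma 6.** The complement of every woven link of order $n$ is a Dehn filling of $M_n^0$. It is also a Dehn filling of $M_n$, whenever $M_n$ is defined.

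*Proof.* We use (3). In the central piece, fill the end $y\to-\infty$ along the vertical slope and the end $y\to+\infty$ along the horizontal slope. This turns its $\mathbb T^2\times\mathbb R$ into $S^3$, with the grid on the Heegaard torus.

In a leaf, the grid consists of the loops $a=\{t=y=0\}$ and $b=\{x=y=0\}$. Fill the lower end along the slope of $a$ and the upper end along the slope of $b$. This again gives $S^3$. The half-cylinders
$$\{t=0,\ y\le0\},\qquad\{x=0,\ y\ge0\}$$
close up to discs bounded by $a$ and $b$. These discs meet only at the vertex.

Removing the vertex ball leaves a ball with two arcs. The discs show that these arcs are simultaneously parallel to two disjoint semicircles of its boundary. Gluing this ball to the central piece inserts a single crossing, with the horizontal strand above the vertical one. Exchanging the two filling slopes inserts the opposite crossing. So we can fill $Y$ to $S^3$ in such a way that $W$ becomes any prescribed woven link. This proves the statement for $M_n^0$.

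Now consider the cores of the two filling tori of a leaf, with the first choice of slopes. The lower core is isotopic, away from $W$, to the circle $\{x=1,\ y=-1\}$. This circle bounds the disc obtained by closing up $\{x=1,\ y\ge-1\}$ in the upper solid torus. That disc meets $a$ once, and misses $b$ and the vertex ball. So the lower core is a meridian of the horizontal strand. By symmetry the upper core is a meridian of the vertical strand. With the other choice of slopes, the roles are exchanged.

For each of the $2n$ components of $W$, choose a leaf through which it passes, using distinct leaves for distinct components. For example, use position $(j,j)$ for row $j$ and position $(j+1,j)$ for column $j$, modulo $n$. In each chosen leaf, select the core that is a meridian of that component.

Perform the same fillings on $M_n$, but leave the $2n$ selected ends unfilled. By Proposition 5, the result is an integral surgery on $W\subset S^3$ with one meridian of each component removed. After an integral surgery, a meridian is isotopic to the core of the surgery torus. So the result is $S^3\setminus W$. ∎

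**Lemma 7.** Let a circle $J$ bound a disc that meets a link $L\subset S^3$ transversely in two points, lying on distinct components $K$ and $K'$. Let $L'$ be obtained by cutting both strands at the disc and rejoining them by a cup on one side and a cap on the other. Then $S^3\setminus L'$ is a Dehn filling of $S^3\setminus(L\cup J)$.

*Proof.* Perform 0-surgery on $J$ and on $K'$. Slide $K$ over $K'$, using a band parallel to an arc in the disc. This replaces $K$ by its band sum with a parallel copy of $K'$. The new component can be pulled off the disc.

Now $J$ is a 0-framed meridian of $K'$, so the surgeries on $J$ and $K'$ cancel (a slam-dunk [GS, §5.3]). The link that remains in $S^3$ is $L'$. ∎

**Lemma 8.** Let $L\subset S^3$ be a link. For every sufficiently large $n$, the manifold $S^3\setminus L$ is a Dehn filling of the complement of some woven link of order $n$.

*Proof.* We may assume that $L$ is nonempty. Let $e_j$ be the tangle in which the adjacent strands $j$ and $j+1$ are replaced by a cup and a cap. We first show that $L$ is the closure of a tangle
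$$\theta\, e_{j_1}\cdots e_{j_r},\tag{4}$$
where $\theta$ is a pure braid and the indices $j_1,\dots,j_r$ are distinct.

Put $L$ in bridge position. Number its intersections with the bridge sphere consecutively along each component, one component after another. On a component with $d$ bridges, up to a shift of labels, the arcs on one side pair the points as
$$(1,2),(3,4),\dots,(2d-1,2d),$$
and the arcs on the other side pair them as
$$(2,3),(4,5),\dots,(2d,1).$$
Both pairings are realized by planar arcs.

A trivial tangle has orientation-preserving self-homeomorphisms realizing every permutation and reversal of its arcs. So each of the two trivial tangles of $L$ is obtained from the corresponding planar one by a braid that respects the labels. Hence $L$ is a pure braid $\theta$ capped off by these two planar pairings.

The tangle $(e_2e_4\cdots e_{2d-2})(e_1e_3\cdots e_{2d-1})$ consists of exactly these two pairings, one at each end. Taking one such block for each component gives (4).

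Now consider a woven link of large order. Its horizontal components form a closed trivial braid in a solid torus $S^1\times D^2$, with the marked points on a circle in $D^2$. Form all crossings by displacing only the vertical components. Each vertical component then lies in its own meridian disc, and we may choose its crossings so that it encloses any prescribed set of marked points. In particular it can be the curve surrounding the chord between any two of them.

The full twists about these curves are Artin's generators of the pure braid group. Surgery with coefficient $\pm1$ on such a curve inserts that generator or its inverse [GS, §5.3]. Use successive vertical components in this way to spell $\theta$.

Use the next $r$ vertical components to surround the pairs $(j_l,j_l+1)$, and apply Lemma 7 to each in turn. The braid is pure, and these pairs are distinct edges of a path, so they contain no cycle. Hence at each step the two strands lie on distinct components, as Lemma 7 requires. Erase all unused components by meridional filling. The result is the complement of the closure of (4). ∎

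## 7. Proofs of the main results

**Proof of Theorem A.** By Proposition 5, only property 3 remains.

By the Lickorish–Wallace theorem, $N$ is obtained by surgery on a link in $S^3$. Isotope $L_0$ off the surgery tori. Then $N\setminus L_0$ is a Dehn filling of a link complement in $S^3$. By Lemmas 8 and 6, it is a Dehn filling of $M_n$ for every large odd $n$. Let $L$ be the union of $L_0$ and the cores of the filling tori. Then $N\setminus L\cong M_n$. ∎

**Proof of Theorem B.** Uniformization, connectedness of the domain, hyperbolicity and the cusp count were established in Sections 3 and 4.

The $2n^2+2$ cusps in the rank two ends have faithful unipotent holonomy. The other $2n$ cusps have holonomy $\langle g^{2n}\rangle$, which is unipotent for even $n$ by (1). Property 3 follows from Lemmas 6 and 8 as above.

In the coordinates $(\xi_1,\xi_2,\xi_3)=(-w,(1+i)z,s)$, the Hermitian form is a multiple of the standard form $\xi_1\bar\xi_3+|\xi_2|^2+\xi_3\bar\xi_1$, and
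$$A=\begin{pmatrix}1&-2+2i&-4\\0&1&2+2i\\0&0&1\end{pmatrix},\quad 
T=\begin{pmatrix}1&0&-2i\\0&1&0\\0&0&1\end{pmatrix},\quad 
I=-\begin{pmatrix}0&0&1\\0&1&0\\1&0&0\end{pmatrix}.$$
So the holonomy lies in $\mathrm{PU}(2,1,\mathbb Z[i])$. ∎

**Proof of Proposition C.** The Gromov–Phillips theorem [G, P] states the following. Let $M$ be an open manifold, and let $\mathcal F$ be a foliation of a manifold $V$, with normal bundle $\nu$. If $f:M\to V$ is covered by a fibrewise surjective bundle map $TM\to\nu$, then $f$ is homotopic to a map transverse to $\mathcal F$.

Let $M=S^3\setminus K$, and let $\rho$ be the representation. Take the flat bundle $V=(\widetilde M\times S^3)/\pi_1M$ with its horizontal foliation. Since $M$ has the homotopy type of a 2-complex, this bundle has a section $f$.

Oriented rank three vector bundles over $M$ are classified by $w_2\in H^2(M;\mathbb Z/2)=0$. Hence $TM\cong f^*\nu$, and $f$ is homotopic to a transverse map $f'$.

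Lifting the homotopy gives an equivariant lift $\widetilde M\to\widetilde M\times S^3$ of $f'$. By transversality, its second component is a $\rho$-equivariant local diffeomorphism $\widetilde M\to S^3$. This is the required developing map. ∎

## References

[A1] M. Acosta, *Spherical CR uniformization of Dehn surgeries of the Whitehead link complement*, Geom. Topol. 23 (2019).

[A2] M. Acosta, *On the limit set of a spherical CR uniformization*, Algebr. Geom. Topol. 22 (2022), 3305–3325.

[CT] F. Costantino and D. Thurston, *3-manifolds efficiently bound 4-manifolds*, J. Topol. 1 (2008).

[D] M. Deraux, *On spherical CR uniformization of 3-manifolds*, Exp. Math. 24 (2015).

[DF] M. Deraux and E. Falbel, *Complex hyperbolic geometry of the figure eight knot*, Geom. Topol. 19 (2015).

[DG] F. Dutenhefner and N. Gusevskii, *Complex hyperbolic Kleinian groups with limit set a wild knot*, Topology 43 (2004).

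[F] E. Falbel, *A spherical CR structure on the complement of the figure eight knot with discrete holonomy*, J. Differential Geom. 79 (2008), 69–110; arXiv:math/0503640.

[FKP] D. Futer, E. Kalfagianni and J. Purcell, *Dehn filling, volume, and the Jones polynomial*, J. Differential Geom. 78 (2008).

[G] M. Gromov, *Stable mappings of foliations into manifolds*, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969).

[GS] R. Gompf and A. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.

[JWX] Y. Jiang, J. Wang and B. Xie, *A uniformizable spherical CR structure on a two-cusped hyperbolic 3-manifold*, Algebr. Geom. Topol. 23 (2023), 4143–4184.

[L] M. Lackenby, *The volume of hyperbolic alternating link complements*, with an appendix by I. Agol and D. Thurston, Proc. London Math. Soc. 88 (2004).

[MX1] J. Ma and B. Xie, *Spherical CR uniformization of the magic 3-manifold*, arXiv:2106.06668.

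[MX2] J. Ma and B. Xie, *Spherical CR uniformizations of a sequence of hyperbolic 3-manifolds*, arXiv:2608.11571.

[MXX] J. Ma, B. Xie and M. Xu, *Complex hyperbolic geometry of chain links*, arXiv:2403.01531.

[P] A. Phillips, *Smooth maps transverse to a foliation*, Bull. Amer. Math. Soc. 76 (1970).

[PW] J. R. Parker and P. Will, *A complex hyperbolic Riley slice*, Geom. Topol. 21 (2017).

[Q] J. Quijas-Aceves, *Spherical CR uniformization for 7 links*, arXiv:2611.30797.

[S] R. E. Schwartz, *Spherical CR Geometry and Dehn Surgery*, Ann. of Math. Stud. 165, Princeton Univ. Press, 2007.
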